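\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks[4]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\bff}{\mathbf f}
\newcommand{\bpsi}{\boldsymbol\psi}
\newcommand{\eps}{\varepsilon}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Collision and stress blow-up in Navier--Stokes flow]{Finite-time collision and stress blow-up\\ when a rigid ball slides along a $C^{2,\alpha}$ boundary\\ in Navier--Stokes flow}
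\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Under no-slip conditions, a rigid ball in a three-dimensional viscous incompressible fluid cannot reach a plane wall in finite time. Computations for a head-on approach suggest that this remains true whenever the wall has bounded curvature. We show that for a freely moving ball the threshold is one full derivative higher. We construct a container whose boundary is $C^{2,\alpha}$ for every $\alpha<1$, and an open set of initial data, for which every finite-energy weak solution collides with the boundary in finite time. No external force and no symmetry are needed, the contacts are nondegenerate, and the stress blows up faster than any power of the remaining time. Under the same geometric hypotheses a $C^{2,1}$ boundary is never reached, so the regularity is optimal in the H\"older scale. We also obtain open sets of colliding solutions for a single wall arbitrarily close to a plane in $C^{1,1}$, and for a $C^\infty$ container with a throat of critical size.
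\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

When a particle suspended in a viscous liquid is close to a wall or to another particle, the stress concentrates in the thin layer between them. For steady Stokes flow this concentration has been quantified in terms of the distance $\eps$. We refer to Ammari, Kang, Kim and Yu \cite{AKKY} and Li and Xu \cite{LX} for two particles, and to Li, Xu and Zhang \cite{LXZ} for a convex particle near a $C^3$ boundary. In those works $\eps$ is a parameter. In the evolution problem it is an unknown, and the concentration becomes a singularity of the flow only if the motion brings $\eps$ to zero. This paper asks when that happens in finite time.

The classical answer is negative and is known as the no-collision paradox. It was proved for disks by Hesla \cite{Hesla} and Hillairet \cite{H}, and for a ball above a plane by Hillairet and Takahashi \cite{HT1}. Hillairet and Sabbagh \cite{HS} treated several balls in $\R^3$, and Bonheure, Hillairet, Patriarca and Sperone \cite{BHPS} a rotating ellipse in a channel. Collisions reappear if the fluid may slip \cite{GHW} or if the surfaces are rough. For a tip $|x'|^{1+\alpha}$ moving perpendicularly to a wall, G\'erard-Varet and Hillairet found the critical exponent $\alpha=1/2$ in dimension two \cite{GH1}. In dimension three the drag is integrable in the distance for every $\alpha<1$, and is not integrable for $\alpha=1$ \cite{GH2}. This points to $C^{1,1}$ as the critical regularity; see the discussions in \cite{Osch,Roblet}.

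To our knowledge, the only collision known for an incompressible Newtonian fluid with no slip, bounded curvature and bounded forces is the example of Hillairet and Takahashi \cite{HT2}. There a ball passes between two obstacles exactly one diameter apart, and the data are symmetric.

We show that the picture given by the head-on approach is misleading. A ball which slides or rolls feels a normal force of order $|\log\eps|$, whose coefficient contains \emph{third} derivatives of the wall. Logarithmic couplings of this kind appear in the formal lubrication expansions of Cox \cite{Cox} and of Claeys and Brady \cite{CB}; see \cite{HK} for a justification of lubrication theory in steady Stokes flow. We derive this force for weak solutions of the Navier--Stokes equations. We then prove that it can pull the ball onto the wall in finite time, in a stable way, if the third derivatives are allowed to be unbounded.

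\subsection{Problem Formulation}

Let $D\subset\R^3$ be a bounded domain of class $C^{1,1}$, and let $B(X)$ be the open unit ball centered at $X$. A position $X$ is \emph{free} if $\overline{B(X)}\subset D$. The ball has density $\rho_s>0$, velocity $V=\dot X$ and angular velocity $\omega$. The fluid has density $1$ and viscosity $\mu>0$. We write $\rho$ for the resulting density in $D$, and
\[
e(\bu)=\tfrac12(\nabla\bu+\nabla\bu^{\mathrm T}),\qquad \sigma[\bu,p]=2\mu e(\bu)-p\,\mathbb I,\qquad D_t=\partial_t+\bu\cdot\nabla .
\]
Given a force $\bff\in L^\infty(0,\infty;L^2(D))$, for instance zero or gravity, we consider
\begin{equation}\label{sys}
\begin{cases}
D_t\bu=\nabla\cdot\sigma[\bu,p]+\bff,\quad\nabla\cdot\bu=0&\text{in }D\setminus\overline{B(X)},\\
\bu=V+\omega\times(x-X)&\text{in }\overline{B(X)},\\
\int_{B(X)}\rho_s(D_t\bu-\bff)\cdot\bpsi=\int_{\partial B(X)}\sigma[\bu,p]n\cdot\bpsi&\text{for all rigid fields }\bpsi,\\
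\bu=0&\text{on }\partial D.
\end{cases}
\end{equation}
Here $n$ is the outer normal of the ball. All fields are extended by zero outside $D$.

The space $\mathcal D$ of initial data consists of the pairs $(X_0,\bu_0)$ such that $X_0$ is free and $\bu_0\in L^2(D)$ is divergence free in $\R^3$ and rigid in $B(X_0)$. It carries the topology of $\R^3\times L^2$. A \emph{test field} is a Lipschitz function $\bw(t,x)$ which is divergence free, rigid in $B(X(t))$, and zero outside $D$.

A \emph{weak solution} with \emph{collision time} $T\in(0,\infty]$ is a pair $(X,\bu)$ with the following properties. On bounded subintervals of $[0,T)$, $X$ is Lipschitz and $\bu\in L^\infty_tL^2\cap L^2_tH^1_0(D)$. The field $\bu$ is divergence free and satisfies the second line of \eqref{sys}. We have $X(0)=X_0$, the position $X(t)$ is free for $t<T$, and $X(T)$ is not free if $T<\infty$. Finally, for every test field and almost every $t<T$,
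\begin{gather}
\Big[\int_D\rho\,\bu\cdot\bw\Big]_0^t=\int_0^t\!\!\int_D\big(\rho\,\bu\cdot D_t\bw-\mu\nabla\bu:\nabla\bw+\rho\,\bff\cdot\bw\big),\label{weak}\\
\Big[\frac12\int_D\rho|\bu|^2\Big]_0^t+\mu\int_0^t\!\!\int_D|\nabla\bu|^2\le\int_0^t\!\!\int_D\rho\,\bff\cdot\bu,\label{energy}
\end{gather}
with $\bu(0)=\bu_0$. These are the usual Leray--Hopf solutions up to the first collision; for their existence see \cite{CST,DE,GLS}. They are not known to be unique, and our statements concern all of them.

We use two geometric conditions. They are required at every position for which $B(X)\subset D$ touches $\partial D$.
\begin{itemize}
\item[(H1)] At each contact point the principal curvatures of $\partial D$, counted positive for convex $D$, are less than $1$.
\item[(H2)] The inner normals of $\partial D$ at the contact points lie in an open hemisphere.
\end{itemize}
Condition (H1) is the strict relative convexity assumed in \cite{LXZ}. Condition (H2) says that the ball is not wedged, and it excludes the example of \cite{HT2}. Both are preserved by small $C^2$ perturbations of $D$.

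Our reference container $D_0$ is the box $(-4,4)\times(0,8)\times(0,8)$, rounded off smoothly within distance $1/10$ of its edges. The ball can touch only its flat faces, so (H1) and (H2) hold.

\subsection{The Main Difficulties and the Equation for the Gap}

Let $\ell=\log(1/\eps)$. Suppose that near the closest point the wall is the graph of a function $h$ whose first and second derivatives vanish at that point. Let $V'$ be the tangential velocity of the center, and $U$ that of the point of the ball nearest to the wall. Proposition \ref{force} gives a precise meaning to the law
\begin{equation}\label{law}
\dot\ell\approx\kappa\,\ell,\qquad \kappa=\Big(\frac15U-\frac9{10}V'\Big)\cdot\nabla\Delta h .
\end{equation}
If $\kappa\approx a/(T-t)$, then $\ell$ grows like $(T-t)^{-a}$ and the gap closes at time $T$. Three difficulties arise.

First, the force $\kappa\ell$ is a lower order term in the lubrication expansion. The usual auxiliary functions leave an error at least as large as this term. We correct them on a scale adapted to the wall. The remaining errors are controlled by the energy when $a$ is not too small.

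Second, the tangential friction is also of order $\ell$, and it could stop the ball first. This requires $a<1$. We work with $a$ near $3/4$.

Third, $\nabla\Delta h$ is the gradient of a bounded function, so it can be large in a fixed direction only on a thin set. A weak solution cannot be aimed at such a set. We overcome this in two ways. Between two walls, the smallness of each gap keeps the other contact point on its track. On a single wall, we use a cubic resonance which acts on all nearby trajectories.

\subsection{Main Results for $C^{2,\alpha}$ and $C^{2,1}$ Boundaries}

\begin{theorem}[Collision]\label{main}
There is a container $D$, obtained from $D_0$ by deforming two adjacent faces, with the following properties.

{\rm(i)} The boundary is $C^\infty$ except at two points, is $C^{2,\alpha}$ for every $\alpha<1$, and satisfies {\rm(H1)} and {\rm(H2)}. For any given $\alpha<1$, the deformation can be taken arbitrarily small in $C^{2,\alpha}$.

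{\rm(ii)} For all $\mu$, $\rho_s$ and $\bff$, there is a nonempty open set $\mathcal O\subset\mathcal D$ such that every weak solution with data in $\mathcal O$ has $T<\infty$. Moreover, for $t<T$,
\begin{equation}\label{gaprate}
\exp\big(-(T-t)^{-5/6}\big)\le\dist\big(B(X(t)),\partial D\big)\le\exp\big(-(T-t)^{-2/3}\big),
\end{equation}
and for almost every $t<T$,
\begin{equation}\label{stressrate}
\|e(\bu(t))\|_{L^\infty}\ge\exp\big((T-t)^{-2/3}\big).
\end{equation}
\end{theorem}

Since $e(\bu)$ is traceless, $|\sigma[\bu,p]|\ge2\mu|e(\bu)|$. Thus \eqref{stressrate} is a lower bound for the Cauchy stress, however the pressure is normalized. The next result shows that $\alpha=1$ cannot be reached.

\begin{theorem}[Optimality]\label{sharp}
If $\partial D$ is $C^{2,1}$ and satisfies {\rm(H1)} and {\rm(H2)}, then $T=\infty$ for every weak solution.
\end{theorem}

\subsection{Main Results for a Single Wall and for a Smooth Container}

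Bounded curvature does not prevent collision even for one ball and one wall.

\begin{theorem}\label{onewall}
There is a deformation of one face of $D_0$, arbitrarily small in $C^{1,1}$ and smooth outside a line segment, with the following property. For all $\mu$, $\rho_s$ and $\bff$, there is a nonempty open subset of $\mathcal D$ from which every weak solution has $T<\infty$ and satisfies \eqref{gaprate}. At time $T$ the ball touches $\partial D$ at exactly one point.
\end{theorem}

If (H2) is dropped, stable collisions occur in smooth containers as well.

\begin{theorem}\label{smooth}
Let $c_1,c_2,c_3$ be the vertices of an equilateral triangle in $\{x_1=0\}$ with $|c_j|=2$, and let $D=\{|x|<10\}\setminus\bigcup_j\overline{B(c_j)}$. For all $\mu$, $\rho_s$ and $\bff$, there is a nonempty open subset of $\mathcal D$ from which every weak solution has $T<\infty$ and $X(T)=0$.
\end{theorem}

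\begin{remark}
Theorem \ref{smooth} uses the grazing mechanism of \cite{HT2}, with a third obstacle in place of the symmetry of the data. In all three collision theorems the ball starts very close to the boundary, with speed near $1$, and it keeps approximately this speed until it hits. For collisions at a single point, we do not decide what happens for regularities strictly between $C^{1,1}$ and $C^{2,1}$.
\end{remark}

Testing the momentum equation with a field adapted to the gap goes back to \cite{H,HT1}. Our fields are built from the Keller-type function, as in \cite{LX,LXZ}. The weight $\delta^{-2}$ in Section \ref{secforce} is the classical squeeze-film pressure; a related device was used for a beam in \cite{GrH}.

Section \ref{secpre} describes the neck regions, and Section \ref{secaux} constructs the auxiliary functions. In Section \ref{secforce} we derive the equation for the gap and prove Theorem \ref{sharp}. Section \ref{seccrit} turns this equation into a criterion for collision. Theorems \ref{main}, \ref{onewall} and \ref{smooth} are proved in Sections \ref{sectwo}, \ref{secone} and \ref{secsmooth}.

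\section{Preliminaries}\label{secpre}

Fix a position $X^*$ such that $B(X^*)\subset D$ touches $\partial D$ exactly at $y_1^*,\dots,y_m^*$. Assume that near these points the principal curvatures are almost everywhere bounded above by a constant less than $1$. Choose a small $r>0$, and then a much smaller ball $\cU$ centered at $X^*$.

For $X\in\cU$, the function $y\mapsto|X-y|^2$ is uniformly convex in graph coordinates on $\partial D\cap\{|y-y_j^*|<4r\}$. It therefore has a unique minimum point $y_j(X)$, which is Lipschitz in $X$. Set
\[
\eps_j=|X-y_j|-1,\qquad\nu_j=\frac{X-y_j}{|X-y_j|}=\nabla_X\eps_j .
\]
A position in $\cU$ is free exactly when all $\eps_j$ are positive. In that case we put
\[
\ell_j=\log(1/\eps_j),\qquad\ell=\ell_1+\dots+\ell_m .
\]
We may assume that $\ell_j\ge1$ and $\eps_j<r^2$.

Choose rotations $R_j(X)$, Lipschitz in $X$, with $R_je_3=\nu_j$. Near $y_j^*$ we use the moving coordinates $x=y_j+R_jz$, $z=(z',z_3)$. We express vectors in this frame and usually drop the index $j$. The wall and the sphere are the graphs
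\[
z_3=h_-(z'),\qquad z_3=h_+(z')=\eps+1-\sqrt{1-|z'|^2},
\]
where $h_-(0)=0$ and $\nabla h_-(0)=0$. The gap $\delta=h_+-h_-$ satisfies $C^{-1}\mathbb I\le\nabla^2\delta\le C\,\mathbb I$. Hence
\begin{equation}\label{geom}
\delta\simeq\eps+|z'|^2,\qquad|h_\pm|\le C\delta,\qquad|\nabla h_\pm|\le C\sqrt\delta .
\end{equation}
The neck region and the Keller-type function are
\[
\Omega_j=\{|z'|<r,\ h_-<z_3<h_+\},\qquad k=\frac{z_3-h_-}{\delta}.
\]
Integrals in $dz'$ are taken over $\{|z'|<r\}$. Throughout, $\chi\in C_c^\infty(-1,1)$ is a fixed even function with $0\le\chi\le1$ and $\chi=1$ on $[-\frac12,\frac12]$.

In Sections \ref{secpre}--\ref{secforce} we consider a weak solution on a bounded subinterval of $[0,T)$ on which $X(t)\in\cU$. Constants may depend on $D,\mu,\rho_s,\bff$ and on a bound for $\sup_t\|\bu\|_{L^2}$, but never on the gaps. In particular $|V|+|\omega|\le C$. Statements at a fixed time hold for almost every time. Put
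\[
E(t)=1+\|\nabla\bu(t)\|_{L^2},\qquad U=(V-\omega\times\nu)',\qquad g(z')=\int_{h_-}^{h_+}|\nabla\bu|\,dz_3 .
\]
Since $\bu$ vanishes on the wall,
\begin{equation}\label{gest}
|\bu|\le g\quad\text{in }\Omega_j,\qquad\int\frac{g^2}{\delta}\,dz'\le E^2 .
\end{equation}

The first lemma expresses the conservation of mass. Its last estimate is due to Starovoitov \cite{Star}.

\begin{lemma}\label{flux}
Let $J=\frac\delta2\int_{h_-}^{h_+}(1-2k)\,\partial_3\bu'\,dz_3$ and $S=-\Div J$. Then
\[
|J|\le\delta g,\qquad S=\dot\eps-V'\cdot z'+\tfrac12U\cdot\nabla\delta+O(\delta),\qquad|\dot\eps|\le CE\sqrt\eps .
\]
\end{lemma}

\begin{proof}
The first bound is clear. Let $\bu_+$ be the trace of $\bu$ on the sphere, and let $n_\pm=(-\nabla h_\pm,1)$. Integration by parts gives $J=\int_{h_-}^{h_+}\bu'\,dz_3-\frac12\delta\bu_+'$. By incompressibility,
\[
S=\bu_+\cdot n_++\tfrac12\Div(\delta\bu_+').
\]
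The rotation is tangent to the sphere, so $\bu_+\cdot n_+=V\cdot n_+=\dot\eps-V'\cdot z'+O(|z'|^3)$. Also $\bu_+'$ is smooth and equals $U$ at $z'=0$. This proves the formula for $S$.

In particular $S=\dot\eps+O(\sqrt\delta)$. Test the equation $S=-\Div J$ with $\chi(|z'|/\sqrt\eps)$. By \eqref{gest},
\[
\eps|\dot\eps|\le C\eps^{3/2}+C\eps^{-1/2}\int_{|z'|<\sqrt\eps}\delta g\,dz'\le CE\eps^{3/2}.\qedhere
\]
\end{proof}

\begin{lemma}\label{kin}
We have $|\partial_th_\pm|+|\partial_t\nabla h_\pm|\le C$. In $\Omega_j$,
\[
|D_tz|\le C(1+|\bu|),\qquad|D_t\delta|+\delta|D_tk|\le C\min\{1+|\bu|,\ g+\sqrt\delta\}.
\]
\end{lemma}

\begin{proof}
The relative velocity $\bv=D_tz$ differs from $\bu$ by a rigid field with bounded coefficients. Its traces $\bv_\pm$ on the two graphs are therefore bounded and Lipschitz in $z'$, and
\[
|\bv-\bv_\pm|+|\bv_+-\bv_-|\le C(g+\delta).
\]
Both graphs are material surfaces, so $\partial_th_\pm=\bv_\pm\cdot n_\pm$. This gives the first assertion. It also gives the identities
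\begin{align*}
D_t\delta&=(\bv_+-\bv_-)\cdot n_-+(\bv'-\bv_+')\cdot\nabla\delta,\\
\delta D_tk&=(1-k)(\bv-\bv_-)\cdot n_-+k(\bv-\bv_+)\cdot n_+ ,
\end{align*}
from which the remaining bounds follow.
\end{proof}

\section{Construction and Estimates of the Auxiliary Functions}\label{secaux}

Let $\bpsi(t)$ be a rigid field, and put $\beta=\max_j|\bpsi(X)\cdot\nu_j|$. In the $j$-th frame, $\bpsi(X)\cdot\nu_j=\psi_3(0)$. For each $j$ we prescribe a planar flux
\[
Q_j=A_jz'+\nabla^\perp\zeta_j,\qquad\tr A_j=-\bpsi(X)\cdot\nu_j .
\]
Here $A_j(t)$ is a matrix, $\nabla^\perp=(-\partial_2,\partial_1)$, and $\zeta_j(t,\cdot)\in C_c^\infty(\{|z'|<r\})$. We assume that these data are locally Lipschitz in time and that, for some $K(t)\ge1$,
\begin{equation}\label{data}
|\bpsi|+|A_j|+|\nabla Q_j|\le C,\quad|\partial_t\bpsi|+|\dot A_j|+|\partial_tQ_j|\le CK,\quad|Q_j|\le C\beta\sqrt\delta .
\end{equation}

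We first define a cutoff. Let $\chi_j$ be smooth, equal to $1$ for $|x-y_j^*|\le2r$ and to $0$ for $|x-y_j^*|\ge3r$. Near $y_j^*$, let $\Theta_j$ equal $3k^2-2k^3$ in the fluid, $1$ in the ball and $0$ outside $D$. Let $\Theta_0$ be a smooth function of $|x-X|$, equal to $1$ in the ball and supported in a fixed thin neighborhood of it. Then
\[
\Theta=\sum_j\chi_j\Theta_j+\Big(1-\sum_j\chi_j\Big)\Theta_0
\]
is $C^{1,1}$, equals $1$ in the ball, and vanishes outside $D$.

Next we choose a vector potential. In the $j$-th frame set
\[
\mathcal T(z)=\int_0^{z_3}\bpsi'(z',\tau)\,d\tau-\frac13\big(\psi_3(z)-\psi_3(0)\big)z' .
\]
Because $\bpsi$ is rigid, $\partial_3\mathcal T=\bpsi'$ and $-\Div_{z'}\mathcal T=\psi_3-\psi_3(0)$. For any planar field $\cF$ we have
\[
\curl(\cF_2,-\cF_1,0)=(\partial_3\cF,-\Div_{z'}\cF).
\]
Thus $\cF=A_jz'+\mathcal T$ yields a polynomial vector potential $\mathbf a_j$ of $\bpsi$. Write $\mathbf a_j-\mathbf a_1=\nabla\pi_j$, where $\pi_j$ is a polynomial vanishing at $y_j$, and put $\mathbf a=\mathbf a_1+\sum_j\nabla(\chi_j\pi_j)$. Define
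\begin{equation}\label{defw}
\bw=\curl(\Theta\mathbf a)+\sum_j\mathbf 1_{\Omega_j}\nabla\Theta\times\nabla\zeta_j .
\end{equation}
The first term equals $\Theta\bpsi+\nabla\Theta\times\mathbf a$. The $j$-th term of the sum is divergence free and vanishes on $\partial\Omega_j$. So $\bw$ is a test field on compact time intervals, and $\bw=\bpsi$ in the ball.

\begin{lemma}\label{lift}
In $\Omega_j$ we have $|\bw|\le C\delta^{-1/2}$. Moreover $\|\bw\|_{L^2}\le C$, and $\cM=\int_D\rho\,\bu\cdot\bw$ satisfies
\begin{equation}\label{mom}
|\cM|\le C,\qquad\dot\cM=-12\mu\sum_j\int\frac{Q_j\cdot J}{\delta^3}\,dz'+O\big(\beta E^2+E\sqrt\ell+KE\big).
\end{equation}
\end{lemma}

\begin{proof}
Outside the necks, $|\bw|+|\nabla\bw|\le C$ and $|\partial_t\bw|\le CK$. That region contributes $O(K+E)$ to the space integral on the right of \eqref{weak}.

In $\Omega_j$, with $\cF=Q_j+\mathcal T$,
\begin{equation}\label{wneck}
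\bw'=\Theta\bpsi'+\partial_3\Theta\,\cF,\qquad w_3=\Theta\psi_3-\nabla'\Theta\cdot\cF .
\end{equation}
By \eqref{geom}, $|\mathcal T|\le C\delta$ and $|\nabla\mathcal T|\le C$. Also
\[
|\nabla'\Theta|\le\frac C{\sqrt\delta},\quad|\partial_3\Theta|+|\nabla'^2\Theta|\le\frac C\delta,\quad|\nabla'\partial_3\Theta|\le\frac C{\delta^{3/2}},\quad\partial_3^2\Theta=\frac{6(1-2k)}{\delta^2}.
\]
The bounds on $\bw$ and $\cM$ follow. Furthermore, every entry of $\nabla\bw$ is $O(1/\delta)$, except for
\[
\partial_3\bw'=6(1-2k)\delta^{-2}Q_j+O(1/\delta).
\]
Since $\int_{\Omega_j}\delta^{-2}\,dz=\int\delta^{-1}dz'\le C\ell$, we obtain
\[
\int_{\Omega_j}\nabla\bu:\nabla\bw=12\int\frac{Q_j\cdot J}{\delta^3}\,dz'+O(E\sqrt\ell).
\]

For the inertial term, write \eqref{wneck} as $\bw=\mathbf m/\delta$, where
\[
\mathbf m=\delta\Theta\bpsi+6k(1-k)\big(\cF,\ (\nabla h_-+k\nabla\delta)\cdot\cF\big).
\]
Regard $\mathbf m$ as a function of $(z',k,t)$. By \eqref{data} and Lemma \ref{kin},
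\[
|\mathbf m|+|\partial_k\mathbf m|\le C(\delta+\beta\sqrt\delta),\qquad|\nabla_{z'}\mathbf m|\le C,\qquad|\partial_t\mathbf m|\le CK .
\]
The rotation of the frame adds $O(|\bw|)$ to $D_t\bw$. The chain rule and Lemma \ref{kin} therefore give
\[
|D_t\bw|\le C\frac{K+|\bu|}\delta+C\frac{\delta+\beta\sqrt\delta}{\delta^2}\big(|D_t\delta|+\delta|D_tk|\big)\le C\frac{K+|\bu|}\delta+\frac{C\beta g}{\delta^{3/2}} .
\]
By \eqref{gest}, $\|\bu/\delta\|_{L^2(\Omega_j)}\le E$. Hence
\[
\int_{\Omega_j}|\bu||D_t\bw|\le C\big(K+\|\bu\|_{L^2}\big)E+C\beta\int\frac{g^2}{\sqrt\delta}\,dz'\le C(KE+\beta E^2).
\]
The force term is bounded, and \eqref{weak} yields \eqref{mom}.
\end{proof}

\section{Asymptotics of the Normal Force and Proof of Theorem \ref{sharp}}\label{secforce}

Let $H=H_j=\nabla^2\delta(0)$. We consider two situations.

\smallskip
\noindent(A) The boundary is $C^{2,1}$. In this case we put $K=1$, $\Lambda=\ell$ and $\kappa_j=0$.

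\smallskip
\noindent(B) There are Lipschitz functions $s(t)$, $\lambda(t)$ with $0<4\lambda\le s\le r$, $|\dot\lambda|\le C$ and $\eps_j\le\lambda^2$. In each neck $h_-$ is smooth for $|z'|\le s/4$, and there
\begin{equation}\label{caseB}
|\nabla^3h_-|\le\frac Cs,\qquad|\nabla^4h_-|\le\frac C{s\lambda}.
\end{equation}
In this case we put $K=1/s$, $\Lambda=\log(1/\lambda)$ and, with $W=H^{-1}V'$,
\begin{equation}\label{kappa}
\kappa_j=(2W-U)\cdot\big(H+2(\tr H)\mathbb I\big)^{-1}\nabla\Delta\delta(0)+\frac12\,W\cdot\nabla\big(\log\det\nabla^2\delta\big)(0).
\end{equation}
For $H=\mathbb I$ this is the coefficient in \eqref{law}.

\begin{prop}\label{force}
Assume {\rm(A)} or {\rm(B)}. Let $\bpsi(t)$ be a rigid field, locally Lipschitz in time, with $|\bpsi|\le C$ and $|\partial_t\bpsi|\le CK$. Put
\[
b_j=\frac{12\pi\,\bpsi(X)\cdot\nu_j}{\tr H_j\sqrt{\det H_j}} .
\]
Then the fluxes $Q_j$ can be chosen so that \eqref{data} holds and
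\begin{equation}\label{gapeq}
\dot\cM=\mu\sum_jb_j\big(\dot\ell_j-\kappa_j\ell_j\big)+O\big(\beta E^2+E\sqrt\ell+\ell+K\Lambda E\big).
\end{equation}
In case {\rm(A)} one can take $Q_j=-(\bpsi(X)\cdot\nu_j)H_jz'/\tr H_j$.
\end{prop}

\begin{proof}
We work in one neck. Write
\[
\delta=\delta_0+d,\qquad\delta_0=\eps+\tfrac12Hz'\cdot z' .
\]
In case (B), let $d_3$ be the cubic Taylor term of $d$, and let $\varpi=\min\{1,|z'|/\lambda\}$. In case (A), let $d_3=0$ and $\varpi=1$. In both cases $\min\{1,K|z'|\}\le\varpi$, and
\begin{equation}\label{taylor}
|\nabla d|\le C|z'|\min\{1,K|z'|\},\quad|\nabla(d-d_3)|\le CK|z'|^2\varpi,\quad\int\frac\varpi\delta\,dz'\le C\Lambda .
\end{equation}
In case (B), the first two bounds follow from Taylor's formula for $|z'|\le s/4$, and from $|\nabla d|\le C|z'|$ elsewhere.

We also have $|\dot H|\le CK$. In case (A) this holds because the second fundamental form is Lipschitz. In case (B) it follows by differentiating $\partial_th_-=\bv_-\cdot n_-$ twice at $z'=0$. One more differentiation shows that the coefficients of $d_3$ have time derivatives $O(K/\lambda)$.

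\smallskip
\emph{Step 1. Choice of the flux.} Define
\[
\gamma=-2\big(H+2(\tr H)\mathbb I\big)^{-1}\nabla\Delta d_3,\qquad Q^1=\delta_0\gamma-2(\gamma\cdot z')Hz'-2\nabla d_3 .
\]
The vector $\gamma$ is chosen so that
\[
\Div Q^1=-\big(H+2(\tr H)\mathbb I\big)\gamma\cdot z'-2\Delta d_3=0 .
\]
Thus $Q^1=\nabla^\perp\zeta$ for a polynomial $\zeta$ with $\zeta(0)=0$. With $\chi_\lambda=\chi(|z'|/\lambda)$, set
\[
\widehat Q=-2Hz'+\nabla^\perp(\chi_\lambda\zeta),\qquad\phi=\chi(|z'|/r)\,(1+\chi_\lambda\,\gamma\cdot z'),\qquad P=\frac\phi{\delta^2},
\]
and
\[
Q_j=\frac{\bpsi(X)\cdot\nu_j}{2\tr H}\,\widehat Q .
\]
In case (A), $\gamma$ and $\zeta$ vanish and no $\lambda$ is needed.

In case (B) we have $\delta\le C\lambda^2$ on the support of $\chi_\lambda$. Therefore
\[
|\nabla(\chi_\lambda\zeta)|\le CK\min\{\delta,\lambda^2\},\qquad|\nabla^2(\chi_\lambda\zeta)|\le CK\lambda,\qquad|\partial_t\nabla(\chi_\lambda\zeta)|\le CK .
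\]
Since $K\lambda\le1$, \eqref{data} holds. In both cases,
\begin{equation}\label{phi}
|\phi-1|\le C\min\{1,K|z'|\},\qquad|\nabla\phi-\gamma|\le CK\varpi .
\end{equation}

\smallskip
\emph{Step 2. Elimination of $J$.} We have $\delta^3\nabla P=\delta\nabla\phi-2\phi\nabla\delta$. By \eqref{taylor} and \eqref{phi}, both this field and $\widehat Q$ equal $-2Hz'+O(K\delta)$. In case (B), for $|z'|\le\lambda/2$, we have the better estimate
\[
\delta^3\nabla P-\widehat Q=d\,\gamma-2(\gamma\cdot z')\nabla d-2\nabla(d-d_3)=O(K|z'|^3/\lambda).
\]
So $|\delta^3\nabla P-\widehat Q|\le CK\delta\varpi$ everywhere. The function $P$ has compact support. Lemma \ref{flux}, \eqref{gest} and \eqref{taylor} now give
\begin{equation}\label{dual}
\int\frac{\widehat Q\cdot J}{\delta^3}\,dz'=\int PS\,dz'+O\Big(K\int\frac{\varpi g}\delta\,dz'\Big)=\int PS\,dz'+O(K\Lambda E).
\end{equation}

\smallskip
\emph{Step 3. Evaluation of $\int PS$.} Let $W=H^{-1}V'$. Since $V'\cdot z'=W\cdot(\nabla\delta-\nabla d)$,
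\[
S=\dot\eps+(\tfrac12U-W)\cdot\nabla\delta+W\cdot\nabla d+O(\delta).
\]
The last term contributes $O(\ell)$. Put $c_H=2\pi/\sqrt{\det H}$. Polar coordinates in the variable $H^{1/2}z'$ give, for any symmetric matrix $A$,
\begin{gather*}
\int\frac{dz'}{\delta_0^2}=\frac{c_H}\eps+O(1),\qquad\int\frac{dz'}{\delta_0}=c_H\ell_j+O(1),\\
\int\frac{Az'\cdot z'}{2\delta_0^2}\,dz'=\frac{c_H}2\tr(H^{-1}A)\,\ell_j+O(|A|).
\end{gather*}
By \eqref{taylor} and \eqref{phi},
\[
\delta^2|P-\delta_0^{-2}|+\delta|\delta^{-1}-\delta_0^{-1}|\le C\min\{1,K|z'|\}.
\]
It follows that
\begin{align*}
\int P\,dz'&=\frac{c_H}\eps+O(K\eps^{-1/2}),\\
\int P\,\nabla\delta\,dz'&=\int\frac{\nabla\phi}\delta\,dz'=c_H\ell_j\gamma+O(K\Lambda),\\
\int P\,W\cdot\nabla d\,dz'&=\frac{c_H}2\tr\big(H^{-1}(W\cdot\nabla)\nabla^2d_3\big)\ell_j+O(K\Lambda).
\end{align*}
Using $|\dot\eps|\le CE\sqrt\eps$ and the definition of $\kappa_j$, we conclude that
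\[
\int PS\,dz'=c_H\big(-\dot\ell_j+\kappa_j\ell_j\big)+O(\ell+K\Lambda E).
\]
Together with \eqref{dual} and \eqref{mom}, this proves \eqref{gapeq}.
\end{proof}

In case (A) the coefficients $b_j$ are Lipschitz in time. So \eqref{gapeq} implies
\begin{equation}\label{caseA}
\Big|\frac d{dt}\Big(\mu\sum_jb_j\ell_j-\cM\Big)\Big|\le C(\beta E^2+E\ell).
\end{equation}

\begin{proof}[Proof of Theorem \ref{sharp}]
Suppose that $T<\infty$, and take $X^*=X(T)$. By (H1) the contact points are isolated, hence finite in number, and case (A) applies for $t$ near $T$. By (H2) there is a constant vector $\bpsi$ with $\bpsi\cdot\nu_j(X^*)>0$ for all $j$. Then $\sum_jb_j\ell_j\simeq\ell$ near $T$. Since $\cM$ is bounded and $E\in L^2(0,T)$, \eqref{caseA} and Gronwall's inequality show that $\ell$ stays bounded. This contradicts $\eps_j(T)=0$.
\end{proof}

\section{A Criterion for Collision}\label{seccrit}

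\subsection{Persistence of the velocity}

Let $\bw(X)$ be a field \eqref{defw} for which $\zeta_j=0$, and for which $\bpsi$ and $A_j$ are Lipschitz functions of $X\in\cU$. Let $V^*$ and $\omega^*$ be the linear and angular velocity of $\bpsi$ at $X=X^*$.

By Lemma \ref{lift}, the integral of $|\bw|^2$ over $\Omega_j\cap\{|z'|<r_1\}$ is at most $Cr_1^2$. Away from the contact points, the formula for $\bw$ is continuous in $X$ up to $X^*$. Hence $\bw(X)$ converges in $L^2$ to a limit $\bw^*$ as $X\to X^*$ through free positions. We consider data with
\begin{equation}\label{near}
|X_0-X^*|+\|\bu_0-\bw^*\|_{L^2}<\vartheta\le1 .
\end{equation}
This is an open condition, and $(X_0,\bw(X_0))$ satisfies it for all free $X_0$ close to $X^*$. By \eqref{energy}, $\sup_t\|\bu\|_{L^2}$ and $\int E^2dt$ are bounded for $t\le1$, uniformly over all such solutions. All constants below are therefore independent of $\vartheta$ and of the solution.

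\begin{lemma}\label{persist}
For every $\eta>0$ there is $\vartheta_0>0$ with the following property. Let \eqref{near} hold with $\vartheta\le\vartheta_0$. Then
\[
|V(t)-V^*|+|\omega(t)-\omega^*|\le\eta
\]
for almost every $t<\min\{T,\vartheta_0\}$ at which $|\cM(t)-\cM(0)|\le\vartheta_0$.
\end{lemma}

\begin{proof}
This is the usual relative energy argument. Expanding the square and using \eqref{energy},
\[
\Big[\int_D\rho|\bu-\bw|^2\Big]_0^t\le Ct+2|\cM(t)-\cM(0)|+\Big[\int_D\rho|\bw|^2\Big]_0^t .
\]
We have $|X(t)-X^*|\le C\vartheta_0$. So the right side and $\|\bu_0-\bw(X_0)\|_{L^2}$ both tend to zero with $\vartheta_0$. It remains to restrict $\bu-\bw$ to the ball, where it is rigid.
\end{proof}

\subsection{The criterion}

Let $D$ be obtained from $D_0$ by deforming $m\in\{1,2\}$ of the faces $\{x_3=0\}$, $\{x_2=0\}$. Let $X^*$, with $X_1^*=0$, be a position at which the ball touches exactly these faces. On each of them we use Cartesian coordinates centered at the contact point, the first coordinate being $x_1$.

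Each deformed face is the graph, with height measured into $D_0$, of a $C^{1,1}$ function $h$ supported in the flat part of the face. We assume that $h=0$ for $x_1\le0$, and that $h$ is smooth for $x_1>0$, with
\begin{equation}\label{wall}
|\nabla^2h|\le\frac1{100},\qquad|\nabla^3h|\le\frac C{x_1},\qquad|\nabla^4h|\le\frac C{x_1}\exp(x_1^{-1/8}).
\end{equation}
Set
\[
s=X_1,\qquad s_0=s(0),\qquad\lambda=\exp(-2s^{-1/8}),\qquad V^*=-e_1 .
\]
Since $|\nabla h|\le|x_1|/100$, the first coordinate of $y_j(X)$ differs from $s$ by at most $s/40$. The part $|z'|\le s/4$ of the wall thus lies in $\{s/2\le x_1\le2s\}$. After a rotation of the graph, \eqref{wall} gives \eqref{caseB}. So case (B) applies whenever $s>0$ is small and $\eps_j\le\lambda^2$.

\begin{prop}\label{crit}
Suppose that there are $\omega^*\in\R^3$ and $\eta,C>0$ such that
\begin{equation}\label{gain}
\frac7{10}\log\frac{s_0}{s(t)}-C\le\int_0^t\kappa_j\,dt'\le\frac45\log\frac{s_0}{s(t)}+C,\qquad1\le j\le m,
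\end{equation}
along every motion of the ball which satisfies, on $[0,t]$,
\begin{equation}\label{motion}
|V-V^*|+|\omega-\omega^*|\le\eta,\qquad|X-X^*|\le\eta,\qquad s>0,\qquad0<\eps_j\le\lambda^2 .
\end{equation}
Then there is a nonempty open set $\mathcal O\subset\mathcal D$ from which every weak solution has $T<\infty$ and $X(T)\in\cU$, and satisfies \eqref{motion} and
\begin{equation}\label{ellrate}
s^{-7/10}\le\ell_j\le s^{-4/5}
\end{equation}
on $[0,T)$. Moreover $s\simeq T-t$, the time $T$ can be made as small as we wish, and \eqref{gaprate} holds.
\end{prop}

\begin{proof}
We may assume that $\eta\le1/10$. Let $\bw(X)$ be the field \eqref{defw} with $Q_j=0$, whose angular velocity is $\omega^*$ and whose linear velocity is the orthogonal projection of $V^*$ onto $\{\nu_1,\dots,\nu_m\}^\perp$. For a small $\vartheta$, let $\mathcal O$ consist of the data which satisfy \eqref{near} and
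\[
s_0>0,\qquad s_0^{-3/4}<\ell_j(0)<2s_0^{-3/4}.
\]
This set is open. It is nonempty because $X_1,\eps_1,\dots,\eps_m$ have independent gradients at $X^*$. Note that $s_0<\vartheta$.

Take a solution with data in $\mathcal O$. Let $[0,t_1)\subset[0,T)$ be the largest interval on which $X\in\cU$, $s>0$, \eqref{ellrate} holds, and
\begin{equation}\label{boot}
\int_0^t\ell\,dt'\le s_0^{1/10}.
\end{equation}
These conditions hold strictly at $t=0$, so $t_1>0$. By \eqref{boot}, $t_1\le s_0^{1/10}$. Hence $|X-X^*|\le C\vartheta^{1/10}$ on $[0,t_1]$.

\smallskip
\emph{Step 1. The velocity.} For the field $\bw(X)$ we have $\beta=0$ and may take $K=1$. Lemma \ref{lift} gives
\[
|\cM(t)-\cM(0)|\le C\int_0^tE\sqrt\ell\,dt'\le Cs_0^{1/20}.
\]
By Lemma \ref{persist} and the lower bound in \eqref{ellrate}, all conditions in \eqref{motion} hold on $[0,t_1)$ if $\vartheta$ is small. In particular $|\dot s+1|\le1/10$. The upper bound in \eqref{ellrate} then gives $\int_0^t\ell\,dt'\le Cs_0^{1/5}$, which improves \eqref{boot}.

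\smallskip
\emph{Step 2. The gaps.} Fix $j$. Apply Proposition \ref{force} in case (B) to the translation $\bpsi(t)\in\operatorname{span}\{\nu_1,\dots,\nu_m\}$ for which $b_j=1$ and $b_i=0$ for $i\ne j$. It satisfies $|\bpsi|\le C$ and $|\partial_t\bpsi|\le C/s$. With the corresponding $\cM$, put
\[
Z=\ell_j-\cM/\mu=\ell_j+O(1).
\]
Since $|\kappa_j|\le C/s$ and $K\Lambda=2s^{-9/8}$,
\[
|\dot Z-\kappa_jZ|\le C\big(E^2+\ell+s^{-9/8}E\big).
\]
Let $I(t)=\exp\int_0^t\kappa_j\,dt'$. By \eqref{gain} and the Cauchy--Schwarz inequality,
\[
\Big|\frac{Z(t)}{I(t)}-Z(0)\Big|\le C+Cs_0^{-7/10}\Big(\int_0^{s_0}s^{7/5-9/4}\,ds\Big)^{1/2}\le Cs_0^{-5/8}.
\]
This is much smaller than $Z(0)\simeq s_0^{-3/4}$. Therefore $\ell_j\simeq s_0^{-3/4}I$, and \eqref{gain} yields
\[
C^{-1}s_0^{-1/20}\,s^{-7/10}\le\ell_j\le Cs_0^{1/20}\,s^{-4/5}.
\]
For small $\vartheta$ this improves \eqref{ellrate}.

\smallskip
\emph{Step 3. Conclusion.} Suppose that $s(t_1)>0$. Then all $\eps_j(t_1)$ are positive, so $t_1<T$. All conditions defining $t_1$ hold strictly at $t_1$, and they involve only continuous functions of time. This contradicts the maximality of $t_1$.

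Thus $s(t_1)=0$, and \eqref{ellrate} gives $\eps_j(t_1)=0$. So $T=t_1\le2s_0$ and $s\simeq T-t$. Since $\frac23<\frac7{10}$ and $\frac45<\frac56$, \eqref{gaprate} follows from \eqref{ellrate} for small $\vartheta$.
\end{proof}

\section{The $C^{2,\alpha}$ Boundary Case: Proof of Theorem \ref{main}}\label{sectwo}

\subsection{The container}

Let $l(x_1)=\exp(-x_1^{-1/8})$. For a small $a>0$, define $h=0$ for $x_1\le0$, and
\[
h(x_1,\tau)=\frac58\,\frac{\tau^3}{x_1}\,\chi\Big(\frac\tau{l(x_1)}\Big)\chi\Big(\frac{x_1}a\Big)\qquad\text{for }x_1>0 .
\]
This function is smooth except at the origin. We have $|\tau|\le l$ on its support, and every power of $1/x_1$ is $O(1/l)$. Hence
\[
|\nabla^nh|\le C_n\,x_1^{-1}\,l(x_1)^{3-n},\qquad n\ge0,
\]
with constants independent of $a$. So $h\in C^2$, and \eqref{wall} holds for small $a$. For every $q<\infty$,
\[
\|\nabla^3h\|_{L^q}^q\le C_q\int_0^ax_1^{-q}\,l(x_1)\,dx_1\longrightarrow0\qquad\text{as }a\to0 .
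\]
By Morrey's inequality, $h\in C^{2,\alpha}$ for every $\alpha<1$, and its norm tends to zero with $a$.

Replace the faces $\{x_3=0\}$ and $\{x_2=0\}$ of $D_0$ by
\[
x_3=h(x_1,x_2-1)\qquad\text{and}\qquad x_2=h(x_1,1-x_3).
\]
For small $a$, the resulting container $D$ has the properties stated in (i).

\subsection{The collision}

Take $X^*=(0,1,1)$ and $\omega^*=e_1$. The ball thus travels along the edge of the box and spins about its direction of travel. We verify \eqref{gain}.

On the line $\tau=0$, the function $h$ and its first two derivatives vanish. At the position $X^0=(s,1,1)$ the ball therefore touches each wall at the point $(x_1,\tau)=(s,0)$. There, for $0<s<a/2$,
\[
H=\mathbb I,\qquad\nabla\Delta h=\Big(0,\frac{15}{4s}\Big).
\]
For the velocities $V^*,\omega^*$ we have $U=-e_1+e_2$ on the first wall and $U=-e_1-e_3$ on the second. In the coordinates $(x_1,\tau)$ of either wall, $V'=(-1,0)$ and $U=(-1,1)$. Formula \eqref{kappa} gives
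\begin{equation}\label{kappa0}
\kappa_j=\Big(\frac15U-\frac9{10}V'\Big)\cdot\nabla\Delta h=\frac3{4s}.
\end{equation}

Now consider a motion satisfying \eqref{motion}. The gradients of $\eps_1$ and $\eps_2$ are close to $e_3$ and $e_2$, and both functions vanish at $X^0$. Hence
\[
|X-X^0|\le C(\eps_1+\eps_2)\le C\lambda^2 .
\]
The coefficient $\kappa_j$ is linear in $(V,\omega)$. By \eqref{caseB}, its coefficients are $O(1/s)$, with Lipschitz constant $O(1/(s\lambda))$ on the segment from $X^0$ to $X$. So \eqref{kappa0} implies
\[
s\kappa_j=\tfrac34+O(\eta+\lambda).
\]
Since $\dot s=-1+O(\eta)$ and $\lambda\le s\le\eta$, \eqref{gain} holds for small $\eta$. Proposition \ref{crit} now gives the open set $\mathcal O$, the collision, and \eqref{gaprate}.

\subsection{Lower bound for the stress}

Along these solutions $|U|\ge1$ in each neck, provided $\eta$ is small. Let $M=\|e(\bu)\|_{L^\infty}$ and $\varphi=\chi(|z'|/\sqrt\eps)$. For $i=1,2$,
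\[
\int_{\Omega_j}2\varphi\,e_{i3}(\bu)\,dz=\int\varphi\,\big(u_{+,i}-u_{+,3}\,\partial_ih_+\big)\,dz'-\int_{\Omega_j}u_3\,\partial_i\varphi\,dz .
\]
The left side is $O(M\eps^2)$. The first term on the right equals $U_i\int\varphi\,dz'+O(\eps^{3/2})$. Since $\partial_3u_3=e_{33}(\bu)$, we have $|u_3|\le M\delta$, so the last term is $O(M\eps^{5/2})$. As $\int\varphi\,dz'\simeq\eps$, we obtain from \eqref{ellrate}
\[
M\ge\frac1{C\eps}\ge\frac1C\exp(s^{-7/10}).
\]
Since $s\simeq T-t$ is small, \eqref{stressrate} follows. Theorem \ref{main} is proved.\qed

\section{The Single Wall Case: Proof of Theorem \ref{onewall}}\label{secone}

We take $X^*=(0,4,1)$ and $\omega^*=-e_2$. Then $V^*-\omega^*\times e_3=0$, so the reference motion is rolling without slipping. Horizontal coordinates are centered at $(0,4)$ from now on. Let
\begin{gather*}
\xi_1=(1,0),\qquad\xi_2=(\sqrt2,1),\qquad\xi_3=\xi_1+\xi_2,\\
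\Gamma(x)=\cos(\xi_1\cdot x)+\cos(\xi_2\cdot x)-\sin(\xi_3\cdot x),\qquad x\in\R^2 .
\end{gather*}
Every nonzero vector in $\mathbb Z\xi_1+\mathbb Z\xi_2$ has a nonzero first component.

For a smooth function $G$ on $\R^2$ with small Hessian, the map $Y\mapsto x=Y+\nabla G(Y)$ is a diffeomorphism. In terms of this change of variables, define
\[
H=\mathbb I+\nabla^2G(Y),\qquad F[G](x)=H^{-1}\big(H+2(\tr H)\mathbb I\big)^{-1}\nabla\Delta G(Y).
\]
Below, $x$ will be the rescaled center of the ball and $Y$ the rescaled closest point of the wall.

\subsection{A cubic resonance}

We write $\langle\cdot\rangle$ for the mean over a period cell of $\Gamma$.

\begin{lemma}\label{mean}
As $a\to0$,
\[
e_1\cdot\langle F[a\Gamma]\rangle=-c_*a^3+O(a^4),\qquad c_*=\frac{3(7+3\sqrt2)}{250}.
\]
\end{lemma}

\begin{proof}
We average in $Y$, with the Jacobian $\det H$. Write $H=\tau\,\mathbb I+H^\circ$, where $\tau=1+\frac a2\Delta\Gamma$ and $H^\circ$ is traceless. Then
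\[
(H^\circ)^2=\varsigma\,\mathbb I,\qquad\varsigma=(\tau-1)^2-a^2\det\nabla^2\Gamma,\qquad\Div H^\circ=\nabla\tau .
\]
Since $H+2(\tr H)\mathbb I=5\tau\,\mathbb I+H^\circ$ and $\nabla\Delta G=2\nabla\tau$,
\[
(\det H)F=\frac{(5\tau^2+\varsigma)\mathbb I-6\tau H^\circ}{25\tau^2-\varsigma}\,2\nabla\tau
=\Big(\frac15\,\mathbb I-\frac{6H^\circ}{25\tau}+\frac{6\varsigma}{125}\,\mathbb I\Big)2\nabla\tau+O(a^4).
\]
Any function of $\tau$ multiplied by $\nabla\tau$ has mean zero. In addition,
\[
\langle\tau^{-1}H^\circ\nabla\tau\rangle=-\langle\log\tau\,\Div H^\circ\rangle=-\langle\log\tau\,\nabla\tau\rangle=0 .
\]
Therefore
\[
\langle F[a\Gamma]\rangle=-\frac6{125}\,a^3\,\big\langle\det\nabla^2\Gamma\ \nabla\Delta\Gamma\big\rangle+O(a^4).
\]
Put $\theta_i=\xi_i\cdot Y$. Any two of the $\xi_i$ span a parallelogram of area $1$, so
\begin{align*}
\det\nabla^2\Gamma&=\cos\theta_1\cos\theta_2-(\cos\theta_1+\cos\theta_2)\sin\theta_3,\\
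\nabla\Delta\Gamma&=|\xi_1|^2\xi_1\sin\theta_1+|\xi_2|^2\xi_2\sin\theta_2+|\xi_3|^2\xi_3\cos\theta_3 .
\end{align*}
The mean of their product is $\frac14(|\xi_3|^2\xi_3-|\xi_1|^2\xi_1-|\xi_2|^2\xi_2)$. Its first component is $(7+3\sqrt2)/4$.
\end{proof}

We now confine the pattern to the strip $1<x_1<2$. Let $\tilde\chi(x_1)=\chi(2x_1-3)$. For small $a>0$, define $N$ and $G$ by
\begin{equation}\label{defG}
2c_*Na^3\int_1^2\tilde\chi^3\,dx_1=\frac34\log2,\qquad G(x)=\frac a{N^2}\,\tilde\chi(x_1)\,\Gamma(Nx).
\end{equation}
Then $N\simeq a^{-3}$ and $\|G\|_{C^2}\le Ca$.

\begin{lemma}\label{strip}
Uniformly in $x_2\in\R$,
\[
-2\int_1^2e_1\cdot F[G](x_1,x_2)\,dx_1=\frac34\log2+O(a).
\]
\end{lemma}

\begin{proof}
Put $\tilde a=a\tilde\chi(x_1)$. Since $|Y-x|\le Ca/N$,
\begin{gather*}
NY+\tilde a\nabla\Gamma(NY)=Nx+O(a/N),\\
\nabla^2G(Y)=\tilde a\nabla^2\Gamma(NY)+O(a/N),\qquad\nabla^3G(Y)=N\tilde a\nabla^3\Gamma(NY)+O(a).
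\end{gather*}
Hence $F[G](x)=NF[\tilde a\Gamma](Nx)+O(a)$, where $\tilde a$ is frozen inside the bracket. Expanding in $\tilde a$ and using $Na^4=O(a)$, we find
\[
F[G](x)=N\sum_{i=1}^3a^i\tilde\chi(x_1)^iF_i(Nx)+O(a).
\]
Each $F_i$ is a polynomial in derivatives of $\Gamma$. It is thus a trigonometric polynomial with frequencies in $\mathbb Z\xi_1+\mathbb Z\xi_2$. After one integration by parts in $x_1$, each nonzero frequency contributes $O(a)$ to the integral. The means of the $e_1\cdot F_i$ are given by Lemma \ref{mean}, and \eqref{defG} completes the proof.
\end{proof}

\subsection{The wall and the collision}

Replace the face $\{x_3=0\}$ of $D_0$ by the graph of
\[
h(x)=-\chi(x_2)\sum_{n\ge1}4^{-n}G(2^nx).
\]
The terms have disjoint supports, so $\|h\|_{C^{1,1}}\le Ca$. The function $h$ is smooth outside a segment of the line $x_1=0$. Fix $a$ so small that this norm is as small as required, and that the error in Lemma \ref{strip} is less than $\frac1{40}\log2$. From now on constants may depend on $a$. Since $|\nabla^ih|\le C_ix_1^{2-i}$, \eqref{wall} holds.

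Consider a motion satisfying \eqref{motion}, during a time interval in which $s$ decreases from $2^{1-n}$ to $2^{-n}$. Put $x=2^nX'$ and $Y=2^ny'$, where $X'$ and $y'$ are the horizontal parts of the center and of the closest point. From $X=y+(1+\eps)\nu$, $|\nabla h|\le Cs$ and $\eps\le s^2$, we get
\[
x=Y+\nabla G(Y)+O(s^2).
\]
The tangent plane at $y$ is inclined by $O(s)$. Therefore \eqref{kappa} gives
\begin{equation}\label{kapscaled}
2^{-n}\kappa_1=-2e_1\cdot F[G](x)-\frac12\,\partial_{x_1}\log\det H+O(\eta+s),
\end{equation}
where $H=\mathbb I+\nabla^2G$ is regarded as a function of $x$. Here we used $V'=-e_1+O(\eta+s)$, $U=O(\eta+s)$ and $\nabla_x=H^{-1}\nabla_Y$.

During this interval $x_1$ goes from $2$ to $1$, the coordinate $x_2$ changes by $O(\eta)$, and $2^ndt=-(1+O(\eta))\,dx_1$. The two main terms in \eqref{kapscaled} are bounded and uniformly Lipschitz in $x$. So we may freeze $x_2$ at the cost of an error $O(\eta)$. The second term then integrates to zero, because $H=\mathbb I$ on both sides of the strip.

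By Lemma \ref{strip}, for small $\eta$ the integral of $\kappa_1$ over the interval lies between $\frac7{10}\log2$ and $\frac45\log2$. The integral over any part of such an interval is $O(1)$. Summing over $n$ gives \eqref{gain}. Theorem \ref{onewall} now follows from Proposition \ref{crit} with $m=1$.\qed

\section{The Smooth Container Case: Proof of Theorem \ref{smooth}}\label{secsmooth}

Here $X^*=0$, $m=3$ and $\eps_j=|X-c_j|-2$, and we are in case (A). Let $s=X_1$ and $s_0=s(0)$, and let $\Pi$ be the orthogonal projection onto $\{x_1=0\}$.

At a free position, $2X\cdot c_j<|X|^2$ for each $j$, and so $2|\Pi X|<|X|^2$. Moreover $\sum_j\big((2+\eps_j)^2-4\big)=3|X|^2$. Every free position in $\cU$ therefore satisfies
\begin{equation}\label{throat}
0<|X|\le2|s|,\qquad\min_j\ell_j\le C\log(1/|s|).
\end{equation}

Let $\bw(X)$ be the field of Proposition \ref{force} for $\bpsi=-e_1$. Consider the data which satisfy \eqref{near}, $s_0>0$ and $\ell(0)<10\log(1/s_0)$. They form an open set. It is nonempty, since $\eps_j\simeq s_0^2$ at $X_0=s_0e_1$. Let $[0,t_1)\subset[0,T)$ be the largest interval on which $X\in\cU$ and
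\begin{equation}\label{boot2}
s>0,\qquad\ell\le s^{-1/8},\qquad\int_0^t\ell^2\,dt'\le s_0^{1/2}.
\end{equation}
Then $0<t_1\le s_0^{1/2}$, and $|X|\le Cs_0^{1/2}$ on this interval.

For our field, $\beta+|b_j|\le C|X|$. By \eqref{throat} and \eqref{boot2}, $|b_j|\ell_j\le C|X|^{7/8}$. So \eqref{caseA} gives $|\cM(t)-\cM(0)|\le Cs_0^{1/4}$. By Lemma \ref{persist}, $|\dot s+1|\le1/10$ if $\vartheta$ is small.

Next apply \eqref{caseA} with $\bpsi=e_2$ and with $\bpsi=e_3$. This gives
\[
\Big|\sum_j\frac{\ell_j\,\Pi\nu_j}{\tr H_j\sqrt{\det H_j}}\Big|\le C\ell(0)+C\int_0^tE\ell\,dt' .
\]
Any two of the three vectors $\Pi\nu_j$ are uniformly independent. Hence the two largest $\ell_j$ are controlled by the smallest one and by the right side. Since $s$ is decreasing, \eqref{throat} yields
\[
\ell(t)\le C\log\frac1{s(t)}+C\int_0^tE\ell\,dt' .
\]
By Gronwall's inequality, $\ell\le C\log(1/s)$. For small $\vartheta$ this strictly improves the last two conditions in \eqref{boot2}. As in Step 3 of the proof of Proposition \ref{crit}, we conclude that $s(t_1)=0$. By \eqref{throat}, $X(t_1)=0$, and so $T=t_1<\infty$. Theorem \ref{smooth} is proved.\qed

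\end{document}
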